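# Simple Harish-Chandra modules over Lie algebras with finitely many roots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the simple weight modules with finite multiplicities over every Lie algebra having finitely many roots with respect to a finite-dimensional toral subalgebra. Each is parabolically induced from a tensor product of a multiplicity-free module given by the orbit method, a torsion-free module from Mathieu's list, and a finite-dimensional module. This extends Lau's classification for reductive current algebras to arbitrary current algebras, equivariant map algebras, root-graded Lie algebras, and all finite-dimensional Lie algebras.

## 1. Introduction

The field $k$ is algebraically closed of characteristic $0$. A *pair* $(L,\mathfrak h)$ is a Lie algebra $L$ with a finite-dimensional abelian ad-diagonalizable subalgebra $\mathfrak h$ such that
$$L=L_0\oplus\bigoplus_{\alpha\in\Delta}L_\alpha,\qquad \Delta\subset\mathfrak h^*\setminus\{0\}\ \text{finite}.$$
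The root spaces may have any dimension. Put $Q=\mathbb Z\Delta$. A *Harish-Chandra (HC) module* is an $\mathfrak h$-weight module with finite-dimensional weight spaces. Examples of pairs are:

- any finite-dimensional Lie algebra $\mathfrak g$ with any such $\mathfrak h$;
- $\mathfrak g\otimes S$, for any commutative associative unital algebra $S$;
- equivariant map algebras $(\mathfrak g\otimes S)^G$, with $\mathfrak h\subset\mathfrak g^G$;
- Lie algebras graded by finite root systems, including central extensions of $\mathfrak g\otimes S$ for semisimple $\mathfrak g$.

### Previous results

Fernando [Fe] and Mathieu [Ma] classified the simple HC modules of reductive Lie algebras; see also [DMP]. In particular, Mathieu classified the *torsion-free* modules of a semisimple Lie algebra. By this we mean the simple HC modules, relative to a Cartan subalgebra, on which all root vectors act bijectively.

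Building on [BLL], Lau [La] treated $\mathfrak g\otimes S$ for $\mathfrak g$ reductive, $\mathfrak h$ a Cartan subalgebra and $S$ finitely generated. Calixto, Futorny and Rocha [CFR] extended this to basic classical Lie superalgebras $\mathfrak g$. We do not consider superalgebras.

For the other pairs, the results I know concern special modules or special algebras. Finite-dimensional simple modules are classified for equivariant map algebras and twisted current algebras [NSS, La2]. Integrable modules over root-graded algebras are studied in [MNS, LM]. Simple HC modules over non-reductive finite-dimensional algebras have been classified case by case, notably for Schrödinger algebras [Du, LLW], conformal Galilei algebras [LMZ] and symplectic oscillator algebras [LZ].

We give the classification for all pairs. Theorem A reduces it to finite-dimensional algebras. Theorem B, the main new result, settles that case.

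### The reduction

Call a simple HC module $V$ *periodic* if, for some subgroup $\Omega\subset Q$, the function $\lambda\mapsto\dim V_\lambda$ is $\Omega$-invariant and is supported on finitely many $\Omega$-cosets. Call it *cuspidal* if moreover $\Omega$ has finite index in $Q$.

The sign of $\ell\in\operatorname{Hom}(Q,\mathbb Q)$ defines a decomposition $L=L^-\oplus L^0\oplus L^+$. For a simple weight $L^0$-module $N$, let $\Pi_\ell(N)$ be the unique simple quotient of $U(L)\otimes_{U(L^0+L^+)}N$, where $L^+N=0$.

The support of a simple weight module lies in one $Q$-coset, so $\ell$ is defined on it up to a constant. If $\ell$ is bounded above there, the *$\ell$-top* is the sum of the weight spaces where $\ell$ is maximal. We say that $(\ell',N')$ *refines* $(\ell,N)$ if $\ell'(\alpha)\ell(\alpha)>0$ for every root with $\ell(\alpha)\ne0$, and $N'$ is isomorphic to the $\ell'$-top of $N$.

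**Theorem A.** *Let $(L,\mathfrak h)$ be any pair.*

1. *Every finitely generated HC module is annihilated by an ideal of finite codimension in $L$.*
2. *The simple HC modules are exactly the $\Pi_\ell(N)$, where $N$ is a periodic $L^0$-module annihilated by $K\cap L^0$ for some ideal $K$ of finite codimension in $L$. One may require $N$ to be cuspidal for $(L^0,\mathfrak h)$.*
3. *Two such data $(\ell,N)$, with $N$ periodic, give isomorphic modules if and only if they are equivalent under the equivalence relation generated by refinement.*

### The periodic modules

Now let $L$ be finite-dimensional, with radical $\mathfrak r$ and nilradical $\mathfrak n$. Then $[L,\mathfrak r]\subset\mathfrak n$ and $\mathfrak r=\mathfrak n+\mathfrak r_0$. The torus $T=\operatorname{Hom}(Q,k^\times)$ and its Lie algebra $\mathfrak d=\operatorname{Hom}(Q,k)$ act on $L$ through the grading.

Fix a $T$-stable Levi subalgebra $\mathfrak s$ [Mo], and identify it with $L/\mathfrak r$. Fix a Cartan subalgebra $\mathfrak t\subset\mathfrak s$ containing the image of $\mathfrak h$. Then $\mathfrak t\subset L_0$, and roots of $\mathfrak s$ restrict to elements of $Q$.

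For $f\in\mathfrak n^*$, let $\mathfrak n^f$ be the radical of the form $f([x,y])$ on $\mathfrak n$. Call $f$ **toric** if the following hold.

- **(T1)** The monoid $\Lambda$ generated by $\{\alpha: f(\mathfrak n_\alpha)\neq0\}$ is a group.
- **(T2)** The $Q/\Lambda$-graded space $\mathfrak n/\mathfrak n^f$ has a homogeneous basis of $2m$ vectors, of degrees $\pm\gamma_1,\dots,\pm\gamma_m$, where the $\gamma_i\in Q$ are $\mathbb Z$-independent modulo $\Lambda$.
- **(T3)** $L\cdot f\subset\mathfrak n\cdot f+\mathfrak d\cdot f$ in $\mathfrak n^*$.

Put $\Gamma=\Lambda\oplus\bigoplus_i\mathbb Z\gamma_i$. A *parameter* for $f$ consists of $\nu\in(k\setminus\mathbb Z)^m$ and a character $\psi$ of the Lie algebra $\mathfrak r_0$ agreeing with $f$ on $\mathfrak n_0$. In §4 we define an explicit $L$-module structure on
$$P(f,\nu,\psi)=q^\nu k[q_1^{\pm1},\dots,q_m^{\pm1}]\otimes k[\Lambda],$$
and an action (4.1) of $\Gamma$ on the parameters by translations.

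**Theorem B.** *Let $(L,\mathfrak h)$ be a finite-dimensional pair, and let $f$ run over representatives of the $T$-orbits of toric forms. The periodic modules are exactly the modules*
$$P(f,\nu,\psi)\otimes M\otimes F,$$
*where*

- *$(\nu,\psi)$ is a parameter for $f$;*
- *$L/\mathfrak r=\mathfrak s'\oplus\mathfrak s''$ is a decomposition into ideals, and the restrictions to $\mathfrak h$ of the simple roots of $\mathfrak s'$ are $\mathbb Z$-independent modulo $\Gamma$;*
- *$M$ is a torsion-free $\mathfrak s'$-module ($M=k$ if $\mathfrak s'=0$), and $F$ is a finite-dimensional simple $\mathfrak s''$-module.*

*A complete isomorphism invariant consists of $f$, the $\Gamma$-orbit of $(\nu,\psi)$, the ideal $\mathfrak s'$, and the classes of $M$ and $F$. The module is cuspidal if and only if $\Gamma$ and the restricted roots of $\mathfrak s'$ span $\mathbb Q\Delta$.*

In these terms, a refinement just replaces $F$ by its top. In §5 we specialize to root-graded and current algebras, and correct the statement of [La, Theorem 4.3].

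The cone arguments of §2 follow [Fe, DMP]. Lemmas 3.3 and 3.4 are graded versions of classical inductions of Dixmier and Kirillov. For Heisenberg radicals, splitting off a Weyl algebra module is the method of [LMZ, LZ]. The main new step is to show that, on every periodic module, the whole nilradical acts by monomials in a Weyl algebra over a Laurent polynomial ring, and generates that algebra.

## 2. Parabolic induction

**Proof of Theorem A(1).** Let $Y$ be a finite sum of weight spaces generating $V$. As $\Delta$ is finite, $LY$ is finite-dimensional. Hence the annihilator of $Y$ has finite codimension in $L$.

The stabilizer of $Y$ is therefore a subalgebra of finite codimension, and it contains $L_0$. Choose root vectors $y_1,\dots,y_r$ forming a basis of a complement. By the PBW theorem,
$$V=\sum y_1^{n_1}\cdots y_r^{n_r}Y.$$
Moving $x\in L$ to the right through these monomials, we see that $xV=0$ provided every
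$$(\operatorname{ad}y_r)^{j_r}\cdots(\operatorname{ad}y_1)^{j_1}x$$
annihilates $Y$. Since $(\operatorname{ad}y_i)^{|\Delta|+1}=0$, these are finitely many conditions on $x$, each of finite codimension. ∎

**Lemma 2.1.** *Let $V$ be a simple module and $\xi\in\operatorname{End}_kV$. If each operator from $L$ is killed by a power of $\operatorname{ad}\xi$, then $\xi$ is injective or locally nilpotent. This applies to root vectors.*

*Proof.* The identity $\xi^nx=\sum_j\binom nj(\operatorname{ad}\xi)^j(x)\xi^{n-j}$ shows that $\bigcup_n\ker\xi^n$ is a submodule. ∎

For a simple HC module $V$, call $\alpha\in\Delta$ *injective* if some element of $L_\alpha$ acts injectively. Let $C(V)\subset\mathbb Q\Delta$ be the convex cone generated by the injective roots.

**Lemma 2.2.** *The form $\ell$ is bounded above on the support of $V$ if and only if $\ell\le0$ on $C(V)$. In that case the $\ell$-top $N$ equals $V^{L^+}$ and is a simple $L^0$-module. Moreover $V\cong\Pi_\ell(N)$ and $C(N)=C(V)\cap\ker\ell$.*

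*Proof.* Necessity is clear. Suppose $\ell\le0$ on $C(V)$. By Theorem A(1) and Lemma 2.1, the image of $L^+$ has a finite basis of locally nilpotent operators. By PBW, $U(L^+)v$ is finite-dimensional for a weight vector $v\ne0$. So $\ell$ is bounded above on $V=U(L^-+L^0)U(L^+)v$.

The top is killed by $L^+$. Any nonzero weight vector $w\in V^{L^+}$ satisfies $V=U(L^-)U(L^0)w$, so it lies in $N$ and generates $N$. This gives all claims but the last.

Finally, $C(V)\cap\ker\ell$ is generated by the injective roots it contains. By Lemma 2.1, a root vector of $L^0$ is injective on $N$ exactly when it is injective on $V$. ∎

An operator is *homogeneous* if it shifts weights by a fixed element of $Q$.

**Lemma 2.3.** *For a simple HC module $V$, the following are equivalent:*

- (a) *$V$ is periodic;*
- (b) *every injective homogeneous operator on $V$ is bijective;*
- (c) *every injective root vector is bijective;*
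- (d) *$C(V)$ is a linear subspace.*

*In that case $C(V)=\mathbb Q\Omega$.*

*Proof.* (a)⇒(b). If $\xi$ is injective of weight $\delta$, the support contains a ray $\lambda+\mathbb N\delta$. So $n\delta\in\Omega$ for some $n>0$, and $\xi^n$ is bijective by equality of dimensions.

(b)⇒(c) is trivial.

(c)⇒(d). The support is stable under translation by $\pm\alpha$ for each injective root $\alpha$. By Lemma 2.2, any $\ell$ that is nonpositive on $C(V)$ vanishes on it. A polyhedral cone with this property is a subspace.

(d)⇒(a). The monoid $\Omega$ generated by the injective roots is a group. Multiplicities do not decrease under translation by $\Omega$, so they are $\Omega$-invariant. By Lemma 2.2, every $\ell$ vanishing on $\Omega$ is bounded above and below on the support. Hence the support is finite modulo $\Omega$.

The last assertion follows because the support determines $\mathbb Q\Omega$. ∎

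**Proof of Theorem A(2).** Let $V$ be a simple HC module. Put $C=C(V)$ and $E=C\cap-C$. The cone of forms that are nonpositive on $C$ spans $E^\perp$. It therefore contains an $\ell$ vanishing on no root outside $E$. The $\ell$-top $N$ has $C(N)=E$, and all roots of $L^0$ lie in $E$. So $N$ is cuspidal and $V\cong\Pi_\ell(N)$. Part (1) supplies $K$.

Conversely, given $N$ and $K$, the module $\Pi_\ell(N)$ is a quotient of the induced $L/K$-module $U((L/K)^-)\otimes N$. The first factor is finite-dimensional in each $\ell$-degree, and $\ell$ is constant on the support of $N$. So all weight spaces are finite-dimensional. ∎

**Proof of Theorem A(3).** If $(\ell',N')$ refines $(\ell,N)$, then $N'\subset\Pi_\ell(N)$ is killed by all root spaces with $\ell'>0$. Hence $\Pi_\ell(N)\cong\Pi_{\ell'}(N')$.

Conversely, let $V\cong\Pi_{\ell_0}(N_0)\cong\Pi_{\ell_1}(N_1)$ with $N_0,N_1$ periodic, and define $C,E$ as above. By Lemmas 2.2 and 2.3, $\ell_i\le0$ on $C$ and $C\cap\ker\ell_i=E$. The same then holds for $\ell_s=(1-s)\ell_0+s\ell_1$, for rational $s\in[0,1]$. So the $\ell_s$-top $N_s$ of $V$ is periodic.

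Subdivide $[0,1]$ at finitely many rational points so that the signs of $\ell_s$ on $\Delta$ are constant on each open subinterval. For $s$ in such a subinterval, $(\ell_s,N_s)$ refines the data at both endpoints, because tops are spaces of $L^+$-invariants. ∎

We need two more facts about periodic modules. The first is essentially due to Fernando.

**Lemma 2.4.** *Let $\mathfrak s$ be semisimple with Cartan subalgebra $\mathfrak t$. Every periodic $(\mathfrak s,\mathfrak t)$-module has the form $M\otimes F$, where $\mathfrak s=\mathfrak s'\oplus\mathfrak s''$, $M$ is torsion-free over $\mathfrak s'$, and $F$ is finite-dimensional and simple over $\mathfrak s''$.*

*Proof.* On a simple HC $\mathfrak s$-module with weight $\lambda$, a root $\beta$ is injective if and only if $\lambda+n\beta$ is a weight for infinitely many $n>0$ ([Fe]; see [La, Proposition 2.2]). So the injective roots are those in $E=\mathbb Q\Omega$.

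For a root $\beta\notin E$, the root vectors for $\pm\beta$ are locally nilpotent. The reflection $s_\beta$ then preserves the support, hence $E$, which forces $\beta\perp E$. Thus the roots inside and outside $E$ define complementary ideals $\mathfrak s'$ and $\mathfrak s''$. By PBW, $\mathfrak s''$ acts locally finitely. The module is therefore $\mathfrak s''$-isotypic, and the claim follows. ∎

**Lemma 2.5.** *If $\xi,\eta$ are homogeneous operators on a periodic module and $[\eta,\xi]=1$, then $\xi$ is not locally nilpotent.*

*Proof.* Suppose it is. For $v\neq0$, take $n\ge1$ minimal with $\xi^nv=0$. Then $\xi^n\eta v=-n\xi^{n-1}v\ne0$, so $\xi\eta$ is injective. By Lemma 2.3, $\eta$ is bijective. Hence $\xi$ is injective, a contradiction. ∎

## 3. Graded Weyl quotients of $U(\mathfrak n)$

In §§3–4, $L$ is finite-dimensional. Let $A_m$ be the Weyl algebra with generators $p_i,q_i$, where $[p_i,q_j]=\delta_{ij}$. Put $\theta_i=q_ip_i$.

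Let $\Lambda\subset Q$ be a subgroup, and let $\gamma_1,\dots,\gamma_m\in Q$ be independent modulo $\Lambda$. Put $\Gamma=\Lambda\oplus\bigoplus\mathbb Z\gamma_i$. The associated *toric Weyl algebra* is the domain
$$\mathcal A=A_m\otimes k[\Lambda],\qquad \deg q_i=\gamma_i=-\deg p_i,\qquad \deg t^\gamma=\gamma\quad(\gamma\in\Lambda).$$
Its centre is $k[\Lambda]$. For $\alpha=\gamma+\sum a_i\gamma_i\in\Gamma$, set $|\alpha|=\sum|a_i|$ and
$$X^\alpha=t^\gamma\prod_{a_i>0}q_i^{a_i}\prod_{a_i<0}p_i^{-a_i}.$$
We reserve the word *monomial* for these elements. We have $\mathcal A_\alpha=k[\theta]X^\alpha=X^\alpha k[\theta]$. Say that $\alpha$ and $\beta=\gamma'+\sum b_i\gamma_i$ *conflict* if $a_ib_i<0$ for some $i$.

For a locally nilpotent derivation $D$ of a domain and $u\neq0$, put $\deg_Du=\max\{n:D^nu\ne0\}$. By the Leibniz rule, $\deg_D$ is additive on products. In particular, $D$ kills units, and $Dy\in\mathcal Ay$ implies $Dy=0$.

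**Lemma 3.1.**

1. *If $u\in\mathcal A_\alpha$ and $\operatorname{ad}u$ is locally nilpotent, then $u\in kX^\alpha$.*
2. *If $\alpha,\beta$ conflict, then $[X^\alpha,X^\beta]$ is nonzero, of degree exactly $|\alpha|+|\beta|-2$ in the $p_i,q_i$. Otherwise it is zero.*

*Proof.* (1) Write $u=g(\theta)X^\alpha$. Given $i$, let $y=q_i$ if $a_i\ge0$, and $y=p_i$ otherwise. Then $y$ commutes with $X^\alpha$. With $e_i$ the $i$th unit vector,
$$[u,y]=\big(g(\theta)-g(\theta\mp e_i)\big)X^\alpha y\in\mathcal Ay.$$
So $[u,y]=0$. The polynomial $g$ is thus periodic in every variable, hence constant.

(2) The Poisson bracket of the symbols is $\sum\pm a_ib_i\,X^\alpha X^\beta/(p_iq_i)$, summed over the $i$ with $a_ib_i<0$. Its terms are linearly independent. If there is no such $i$, all the factors commute. ∎

**Lemma 3.2.** *Let $\pi:U(\mathfrak n)\to\mathcal A$ be a graded homomorphism with $\mathcal A=k[\Lambda]\operatorname{im}\pi$. Then $\pi(\mathfrak n)=\bigoplus_{\alpha\in\Sigma}kX^\alpha$ for a finite set $\Sigma$ that meets every coset $\pm\gamma_i+\Lambda$. Moreover*
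$$\pi\text{ is surjective}\iff\Lambda\subset\mathbb N\Sigma\iff\mathbb N(\Sigma\cap\Lambda)=\Lambda .$$

*Proof.* For $x\in\mathfrak n$, the derivation $\operatorname{ad}\pi(x)$ is nilpotent on a generating set of $\mathcal A$, hence locally nilpotent. Lemma 3.1(1) gives the description of $\pi(\mathfrak n)$.

By Lemma 3.1(2), the sum of two conflicting elements of $\Sigma$ lies in $\Sigma$. So a shortest expression $\delta=\sum\alpha_j$ of an element $\delta\in\mathbb N\Sigma$ has no conflicts, and
$$|\delta|=\sum_j|\alpha_j|.$$
By hypothesis $\mathbb N\Sigma+\Lambda=\Gamma$. The case $|\delta|=1$ therefore shows that $\Sigma$ meets $\pm\gamma_i+\Lambda$. The case $|\delta|=0$ gives $\mathbb N\Sigma\cap\Lambda=\mathbb N(\Sigma\cap\Lambda)$, which proves the second equivalence.

If $\pi$ is surjective, then $\mathbb N\Sigma=\Gamma$. If $\mathbb N(\Sigma\cap\Lambda)=\Lambda$, then $k[\Lambda]\subset\operatorname{im}\pi$, so $\pi$ is surjective. ∎

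We use the following standard facts from [Di, §§1.12, 4.6, 4.7, 6.1, 6.2].

- **(D1)** Derivations of $A_m$ are inner, and hence so are $k[\Lambda]$-linear derivations of $\mathcal A$. If $[p,q]=1$ in an algebra on which $\operatorname{ad}p$ and $\operatorname{ad}q$ are locally nilpotent, the algebra is the tensor product of $k\langle p,q\rangle\cong A_1$ and its centralizer.
- **(D2)** A *polarization* at $f\in\mathfrak n^*$ is a subalgebra $\mathfrak p$ that is a maximal isotropic subspace for $f([\,,])$. Given a complete flag of ideals of $\mathfrak n$, the sum of the radicals of this form on its members is a polarization (Vergne).
- **(D3)** The annihilator $I(f)$ of $U(\mathfrak n)\otimes_{U(\mathfrak p)}k_f$ is a maximal ideal independent of $\mathfrak p$. One has $I(f)=I(f')$ if and only if $f$ and $f'$ lie in the same coadjoint orbit.

By (D3), the stabilizer of $I(f)$ in $\operatorname{Aut}\mathfrak n$ is $\exp(\operatorname{ad}\mathfrak n)\operatorname{Stab}(f)$. Passing to Lie algebras, we get, for a derivation $D$ of $\mathfrak n$,
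$$D\,I(f)\subset I(f)\iff D\cdot f\in\mathfrak n\cdot f.\tag{3.1}$$

**Lemma 3.3.** *Let $\mathcal R$ be a $Q$-graded algebra with centre $Z=k[\Lambda]$. Suppose it is generated by a graded nilpotent Lie $Z$-subalgebra $\mathfrak N\supset Z$ that is finitely generated as a $Z$-module. Then $\mathcal R=A_m\otimes Z$, with homogeneous Weyl generators.*

*Proof.* Graded $Z$-modules are free, and we induct on the rank of $\mathfrak N$. If $\mathfrak N=Z$, take $m=0$. Otherwise choose a homogeneous $q\in\mathfrak N\setminus Z$ with $[\mathfrak N,q]\subset Z$. Since $q$ is not central, some homogeneous $p\in\mathfrak N$ has $[p,q]=1$. By (D1), $\mathcal R=A_1\otimes\mathcal R'$, where $\mathcal R'$ is graded with centre $Z$.

Let $\mathfrak N^q$ be the centralizer of $q$ in $\mathfrak N$. Then $\mathfrak N=Zp\oplus\mathfrak N^q$ and $\mathfrak N^q\subset k[q]\otimes\mathcal R'$. Setting $q=0$ maps $\mathfrak N^q$ onto a graded nilpotent Lie algebra $\mathfrak N'\subset\mathcal R'$ of rank smaller than that of $\mathfrak N$. As $\mathfrak N^q$ is stable under $\operatorname{ad}p=\partial/\partial q$, we have $\mathfrak N^q\subset k[q]\otimes\mathfrak N'$. So $\mathfrak N'$ generates $\mathcal R'$, and induction applies. ∎

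**Lemma 3.4.** *Let a finite-dimensional nilpotent Lie algebra $\mathfrak n$ be graded by an abelian group, and let $f\in\mathfrak n^*$ vanish in nonzero degrees. There is a graded surjection $\pi_0:U(\mathfrak n)\to A_m$ such that:*

- *the $p_i,q_i$ are homogeneous, with the degrees of a homogeneous basis of $\mathfrak n/\mathfrak n^f$;*
- *for $x\in\mathfrak n$, the constant term of $\pi_0(x)$ in the basis $q^{\mathbf a}p^{\mathbf b}$ is $f(x)$.*

*Proof.* We induct on $\dim\mathfrak n$. For abelian $\mathfrak n$, take $m=0$. If the centre meets $\ker f$ nontrivially, divide by this graded ideal. So assume that $\mathfrak n$ is nonabelian with centre $kz$, where $f(z)=1$ and $\deg z=0$.

Choose homogeneous $p,q$ with $[\mathfrak n,q]=kz$ and $[p,q]=z$. Subtracting multiples of $z$, we may assume $f(p)=f(q)=0$. The centralizer $\mathfrak n'$ of $q$ is a graded ideal, and $\mathfrak n=kp\oplus\mathfrak n'$.

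Let $\pi':U(\mathfrak n')\to A_{m-1}$ be given by induction for $f|_{\mathfrak n'}$. It sends the central elements $q,z$ of $\mathfrak n'$ to scalars, necessarily $0$ and $1$. Define
$$\pi_0(p)=p_m,\qquad\pi_0(x)=\sum_j\frac{q_m^j}{j!}\,\pi'\big((\operatorname{ad}p)^jx\big)\quad(x\in\mathfrak n').$$
This is a homomorphism, because $\operatorname{ad}p$ is a derivation of $\mathfrak n'$ and $\operatorname{ad}p_m=\partial/\partial q_m$. It has the required constant terms, and it is graded if we set $\deg q_m=\deg q=-\deg p_m$. It is surjective, since $\pi_0(q)=q_m$ and
$$\pi'(x)=\sum_j\frac{(-q_m)^j}{j!}\,\pi_0\big((\operatorname{ad}p)^jx\big).$$
Finally, the radical of $f([\,,])$ on $\mathfrak n'$ is $\mathfrak n^f\oplus kq$, which gives the assertion on degrees. ∎

Let $J(f)$ be the span of the $Q$-homogeneous elements of $I(f)$. It is an ideal depending only on the $T$-orbit of $f$.

**Proposition 3.5.** *The map $f\mapsto J(f)$ is a bijection from the $T$-orbits of forms satisfying (T1) and (T2) to the graded ideals of $U(\mathfrak n)$ whose quotient is a toric Weyl algebra. The data $\Lambda,\gamma_i$ of the quotient are those of $f$. The ideal $J(f)$ is $L$-stable if and only if (T3) holds.*

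*Proof.* **From ideals to forms.** Let $\pi:U(\mathfrak n)\to\mathcal A$ be a graded surjection. Using Lemma 3.2, define $f$ by
$$\pi(x)=f(x)t^\alpha\quad(x\in\mathfrak n_\alpha,\ \alpha\in\Lambda),\qquad f(\mathfrak n_\alpha)=0\quad(\alpha\notin\Lambda).\tag{3.2}$$
That lemma gives (T1), with the same group $\Lambda$.

Let $\pi_0:U(\mathfrak n)\to A_m$ be obtained by setting all $t^\gamma=1$. The Lie algebra $\mathfrak m=\pi_0(\mathfrak n)$ is spanned by monomials and contains all $p_i,q_i$. The form $f$ is the coefficient of $1$. The bracket of two monomials of $\mathfrak m$ is a multiple of a monomial. By Lemma 3.1(2), it is a nonzero constant only for the pairs $\{p_i,q_i\}$. Hence $\mathfrak n^f$ is the preimage of the span of the monomials other than the $p_i,q_i$. This proves (T2).

A flag of graded ideals gives, by (D2), a $Q/\Lambda$-graded polarization $\mathfrak p\supset\mathfrak n^f$. The degrees $\pm\gamma_i$ are distinct modulo $\Lambda$, so $\pi_0(\mathfrak p)$ contains exactly one of $p_i,q_i$ for each $i$. Replace $(q_i,p_i)$ by $(-p_i,q_i)$ where necessary. Then $\pi_0(\mathfrak p)$ is spanned by all monomials of $\mathfrak m$ except $p_1,\dots,p_m$.

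This subalgebra contains no nonconstant monomial in the $p_i$ alone, since repeated brackets with the $q_j$ would then produce some $p_i$. So $\mathfrak p$ acts by $f$ on the generator of the faithful $A_m$-module $A_m/\sum A_mq_i$. Therefore $I(f)\subset\ker\pi_0$, and equality holds by (D3). Setting $t^\gamma=1$ is injective on each $\mathcal A_\alpha$, so $\ker\pi=J(f)$.

**From forms to ideals.** Let $f$ satisfy (T1) and (T2). Apply Lemma 3.4 to the $Q/\Lambda$-grading, choosing the signs and order of the $\gamma_i$ so that $\deg q_i=\gamma_i+\Lambda$. Each specialization map $\mathcal A_\alpha\to(A_m)_{\alpha+\Lambda}$ is bijective. So $\pi_0$ lifts to a $Q$-graded homomorphism $\pi:U(\mathfrak n)\to\mathcal A$ with $\mathcal A=k[\Lambda]\operatorname{im}\pi$.

By Lemma 3.2 and the condition on constant terms, (3.2) holds. Then (T1) and Lemma 3.2 show that $\pi$ is surjective. By the first part, its kernel is $J(f)$.

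**Injectivity.** Suppose $J(f)=J(f')$. The induced graded isomorphism of the quotients identifies their centres. So $\Lambda=\Lambda'$, and $t^\gamma\mapsto\tau(\gamma)t^\gamma$ for a character $\tau$ of $\Lambda$. Extend $\tau$ to $Q$. By (3.2), $f'\in Tf$.

**Stability.** Assume (T3), and let $x\in L$ be homogeneous. By (3.1), $\operatorname{ad}x-d$ preserves $I(f)$ for some $d\in\mathfrak d$. If $u\in I(f)$ is homogeneous, then $du\in ku$, so $[x,u]$ is a homogeneous element of $I(f)$. Hence $J(f)$ is $L$-stable.

Conversely, suppose $x\in L$ induces a derivation $D$ of $\mathcal A$. It preserves $k[\Lambda]$. The map $\gamma\mapsto D(t^\gamma)|_{t=1}$ is additive, so it extends to some $d\in\mathfrak d$. Then $D-d$ preserves the ideal generated by the $t^\gamma-1$. Thus $\operatorname{ad}x-d$ preserves $I(f)$, and (3.1) gives (T3). ∎

## 4. Proof of Theorem B

### The modules $P(f,\nu,\psi)$

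For each chosen toric form $f$, fix a graded surjection $\pi:U(\mathfrak n)\to\mathcal A$ with kernel $J(f)$, as in Proposition 3.5. Each $y\in L$ induces a derivation $D_y$ of $\mathcal A$.

Let $y\in L_0$. Then $D_y$ preserves each line $kt^\gamma$ and each line $kX^\alpha$ with $\alpha\in\Sigma$. By Lemma 3.2, $p_i$ and $q_i$ are eigenvectors. Their eigenvalues are opposite, since $[p_i,q_i]=1$. So $D_y$ acts on $\mathcal A_\alpha$ by a scalar $d_y(\alpha)$, additive in $\alpha$. For $y\in\mathfrak n_0$ we have $\pi(y)=f(y)$ and $d_y=0$.

The algebra $\mathfrak s$ is generated by ad-nilpotent elements, so it kills the units $t^\gamma$. By (D1) it acts by inner derivations, giving a Lie homomorphism $\mathfrak s\to\mathcal A/k[\Lambda]$. By Whitehead's lemma, this lifts uniquely to a Lie homomorphism $\sigma:\mathfrak s\to\mathcal A$. By uniqueness, $\sigma$ is $T$-equivariant, hence graded.

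Let $(\nu,\psi)$ be a parameter. The algebra $\mathcal A$ acts on $P=P(f,\nu,\psi)$, with $p_i=\partial/\partial q_i$. Since no $\nu_i$ is an integer, the vectors $v_\alpha=X^\alpha q^\nu$, $\alpha\in\Gamma$, form a basis, and
$$P\cong\mathcal A\Big/\sum_i\mathcal A(\theta_i-\nu_i).$$
Let $\mathfrak n$ act through $\pi$, let $\mathfrak s$ act through $\sigma$, and put
$$y\,v_\alpha=(\psi(y)+d_y(\alpha))\,v_\alpha\qquad(y\in\mathfrak r_0).$$

The two definitions agree on $\mathfrak n_0$. They give a representation of $\mathfrak r=\mathfrak n+\mathfrak r_0$ in which $[y,u]=D_yu$ for $u\in\mathcal A$. To obtain a representation of $L$, we need
$$D_y\sigma(x)=\pi([y,x])\qquad(x\in\mathfrak s,\ y\in\mathfrak r).$$
For $y\in\mathfrak n$ this is the definition of $\sigma$. If $y$ centralizes $\mathfrak s$, then $D_y\sigma(\mathfrak s)$ is central, so $D_y\sigma$ vanishes on $[\mathfrak s,\mathfrak s]=\mathfrak s$. These cases suffice, since $\mathfrak r=\mathfrak n+\mathfrak r^{\mathfrak s}$.

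The action respects the grading of $P$ by the lines $kv_\alpha$. So $P$ is a multiplicity-free weight module supported on a coset of $\Gamma$.

For $\alpha=\gamma+\sum a_i\gamma_i$, the joint eigenvalue of the $\theta_i$ and $\mathfrak r_0$ on $v_\alpha$ is the parameter
$$\alpha\cdot(\nu,\psi):=\big(\nu+\mathbf a,\ y\mapsto\psi(y)+d_y(\alpha)\big).\tag{4.1}$$
These eigenvalues are pairwise distinct. Indeed, $\mathfrak h\subset\mathfrak s_0+\mathfrak r_0$ and $\mathfrak s$ kills $k[\Lambda]$, so the $d_y$ with $y\in\mathfrak r_0$ separate the points of $\Lambda$.

Monomials act bijectively on $P$. It follows that $P$ is simple over $\mathfrak r$, with $\operatorname{End}_{\mathfrak r}P=k$. By the presentation above, two parameters give isomorphic $\mathfrak r$-modules exactly when they lie in one $\Gamma$-orbit. Such an isomorphism is $\mathcal A$-linear, hence $L$-linear.

### Sufficiency and uniqueness

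Let $V=P\otimes M\otimes F$ be as in the theorem. By the density theorem, its $\mathfrak r$-submodules have the form $P\otimes Y$ for subspaces $Y\subset M\otimes F$. Such a submodule is $L$-stable only if $Y$ is. So $V$ is simple.

Let $\Omega$ be generated by $\Gamma$ and the restricted roots of $\mathfrak s'$. By the independence hypothesis, $P\otimes M$ has constant finite multiplicity on a single $\Omega$-coset. Hence $V$ is periodic, and it is cuspidal exactly when $\Omega$ has finite index in $Q$.

The annihilator of $V$ in $U(\mathfrak n)$ is $J(f)$, which determines $f$. The restriction to $\mathfrak r$ determines $P$. Finally, $M\otimes F\cong\operatorname{Hom}_{\mathfrak r}(P,V)$ as $L/\mathfrak r$-modules. This proves the isomorphism criterion.

### Necessity

Let $V$ be periodic. Let $\mathcal B$ be the image of $U(\mathfrak n)$ in $\operatorname{End}_kV$, and let $Z$ be the centre of $\mathcal B$. The adjoint action of $L$ on $\mathcal B$ is locally finite and preserves $Z$.

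**Step 1. Every nonzero homogeneous $z\in Z$ is bijective.**

Choose a finite-dimensional $L$-stable subspace $Y\subset Z$ containing $z$. For $\xi\in Z$, the operator $(\operatorname{ad}\xi)^2$ kills the image of $L$. By Lemmas 2.1 and 2.3, each homogeneous element of $Y$ is bijective or locally nilpotent. Let $Y'$ be the span of the locally nilpotent ones.

Let $\xi$ be one of these, let $x\in L$ be homogeneous, and put $c=[x,\xi]$. If $c\notin Y'$, then $c$ is bijective and $[c^{-1}x,\xi]=1$, contradicting Lemma 2.5. So $Y'$ is $L$-stable, and its common kernel is a submodule. This kernel is nonzero, as $Y'$ is spanned by finitely many commuting locally nilpotent operators. Hence $Y'=0$, and $z$ is bijective.

**Step 2. Inverting these elements gives a toric Weyl algebra.**

Let $\mathcal A\subset\operatorname{End}_kV$ be generated by $\mathcal B$ and the inverses from Step 1. Its centre is the corresponding localization of $Z$, in which all nonzero homogeneous elements are invertible. The degree-zero part of the centre is a field acting on a nonzero finite-dimensional weight space, so it is $k$. The centre is therefore $k[\Lambda]$, where $\Lambda$ is the free abelian group generated by the weights of $Z$.

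Apply Lemma 3.3 to the $k[\Lambda]$-span of $1$ and the image of $\mathfrak n$. We get $\mathcal A=A_m\otimes k[\Lambda]$ with homogeneous generators. Put $\gamma_i=\deg q_i$.

We have $[L,\mathcal A]\subset\mathcal A$, and $\operatorname{ad}p_i,\operatorname{ad}q_i$ are locally nilpotent on $\mathcal A$. By Lemmas 2.1, 2.5 and 2.3, all $p_i$ and $q_i$ are bijective on $V$.

Choose a weight vector $v\neq0$ with $\theta_iv=\nu_iv$ for all $i$. For $\mathbf a\in\mathbb Z^m$ and $\gamma\in\Lambda$, the nonzero vector $q^{\mathbf a}t^\gamma v$ has $\theta$-eigenvalue $\nu+\mathbf a$. The multiples of a relation $\gamma+\sum a_i\gamma_i=0$ with $\mathbf a\ne0$ would thus give infinitely many independent vectors of one weight. So the $\gamma_i$ are independent modulo $\Lambda$.

**Step 3. $\mathcal B=\mathcal A$.**

By Lemma 3.2, the image $\bar{\mathfrak n}$ of $\mathfrak n$ is spanned by monomials $X^\alpha$, $\alpha\in\Sigma$. All of them are bijective on $V$. Since $\Lambda\subset\mathbb Z\Sigma$, the same lemma reduces us to showing that $\mathbb N\Sigma$ is a group.

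Consider the pair $(L,\tilde{\mathfrak h})$ with $\tilde{\mathfrak h}=\mathfrak h+\mathfrak t$. The module $V$ is generated by a common eigenvector of $\tilde{\mathfrak h}$, so it is an HC module for this pair. Injective $\tilde{\mathfrak h}$-root vectors are $\mathfrak h$-homogeneous, hence bijective. By Lemma 2.3, the cone $\tilde C$ of $V$ for the new pair is a subspace.

Let $\tilde\Sigma$ be the set of $\tilde{\mathfrak h}$-weights of $\bar{\mathfrak n}$, and let $\Phi$ be the set of $\tilde{\mathfrak h}$-roots of $\mathfrak s$. The nonzero weights of $L/\mathfrak n$ lie in $\Phi$, so
$$\tilde\Sigma\subset\tilde C\subset\mathbb Q_{\ge0}\tilde\Sigma+\mathbb Q\Phi .$$
The Weyl group $W$ of $\mathfrak s$ acts on $\tilde{\mathfrak h}^*$ by the usual reflections. It preserves $\tilde\Sigma$, because $\bar{\mathfrak n}$ is a finite-dimensional $L$-module.

Given $\alpha\in\tilde\Sigma$, write $-\alpha=\delta+\varphi$ with $\delta\in\mathbb Q_{\ge0}\tilde\Sigma$ and $\varphi\in\mathbb Q\Phi$. Summing over $W$ kills $\varphi$ and gives
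$$-\alpha=\sum_{w\ne1}w\alpha+\sum_ww\delta\in\mathbb Q_{\ge0}\tilde\Sigma .$$
Restricting to $\mathfrak h$, we get $-\Sigma\subset\mathbb Q_{\ge0}\Sigma$. Hence $\mathbb N\Sigma$ is a group.

**Step 4. The tensor decomposition.**

The annihilator of $V$ in $U(\mathfrak n)$ is $L$-stable. By Step 3 and Proposition 3.5, it equals $J(f)$ for one of the chosen toric forms $f$. We now use the fixed presentation $\pi$ attached to $f$. Its generators $p_i,q_i$ are bijective on $V$, by the argument of Step 2.

The $\theta_i$ commute with one another and with the solvable algebra $\mathfrak r_0$. By Lie's theorem, these operators have a common eigenvector $v$ in some weight space, with eigenvalue $(\nu,\psi)$. The character $\psi$ agrees with $f$ on $\mathfrak n_0$. Also $\nu_i\notin\mathbb Z$, since $\theta_i$ is injective and has eigenvalue $\nu_i+n$ on $q_i^nv$ for all $n\in\mathbb Z$. So $q^\nu\mapsto v$ defines a nonzero $\mathfrak r$-homomorphism from $P=P(f,\nu,\psi)$ to $V$.

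The space $H=\operatorname{Hom}_{\mathfrak r}(P,V)$ is an $L/\mathfrak r$-module, and evaluation $P\otimes H\to V$ is $L$-linear. It is injective because $P$ is simple over $\mathfrak r$ with endomorphism ring $k$. Hence $V\cong P\otimes H$.

It follows that $H$ is simple with finite-dimensional $\mathfrak h$-weight spaces. It is therefore an HC module for $(\mathfrak s,\mathfrak t)$. If a root vector $e\in\mathfrak s$ is injective on $H$, then $1\otimes e$ is injective and homogeneous on $V$, hence bijective. By Lemmas 2.3 and 2.4, $H=M\otimes F$.

Finally, $P\otimes M$ is graded by the external direct sum of $\Gamma$ and the root lattice of $\mathfrak s'$, with every component nonzero. Since $V$ has finite multiplicities, this group injects into $Q$. That is the independence condition. ∎

## 5. Root-graded and current algebras

**Corollary 5.1.** *Suppose $\mathfrak h$ is a Cartan subalgebra of a finite-dimensional reductive subalgebra $\mathfrak g\subset L$ whose root system is $\Delta$. Put $\mathfrak l=[\mathfrak g,\mathfrak g]$. The cuspidal $L$-modules are exactly the $\phi^*M\otimes F$, where*

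- *$\phi:L\to\mathfrak l$ is a homomorphism restricting to the identity on $\mathfrak l$;*
- *$M$ is a torsion-free $\mathfrak l$-module;*
- *$F$ is a finite-dimensional $L$-module that is simple over $\ker\phi$.*

The hypothesis passes to every $L^0$. So, with Theorem A, this describes all simple HC modules of $L$.

*Proof.* These modules are simple by the density theorem, and they are clearly cuspidal.

Conversely, let $V$ be cuspidal. No coroot vanishes on its support, so $\mathfrak l$ acts faithfully. Replace $L$ by its image, which is finite-dimensional by Theorem A(1), and write $V=P\otimes M\otimes F$ by Theorem B.

Root vectors kill the units $t^\gamma$. So $\Lambda$ vanishes on all coroots, and $\Lambda=0$. Suppose $m>0$. Then $q_1\in\pi(\mathfrak n)$ by Lemma 3.2, so $\gamma_1$ is a root of $\mathfrak l$. Take $0\ne e\in\mathfrak l_{-\gamma_1}$. By $\mathfrak{sl}_2$-theory in $\pi(\mathfrak n)$, we have $D_e^2q_1\ne0$. But $D_eq_1\in\pi(\mathfrak n_0)\subset k$, a contradiction. Hence $\dim P=1$.

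The simple roots of $\mathfrak s'$ now restrict to a basis of $\mathbb Q\Delta$. So $\mathfrak s'$ has the same rank as $\mathfrak l$ and at most as many roots, and the projection $\mathfrak l\to\mathfrak s'$ kills no coroot. This projection is therefore an isomorphism. It identifies $L\to\mathfrak s'$ with the required $\phi$, and $P\otimes F$ is simple over $\ker\phi\supset\mathfrak s''$. ∎

**Corollary 5.2.** *Let $\mathfrak g$ be finite-dimensional simple with Cartan subalgebra $\mathfrak h$, and let $S$ be any commutative associative unital algebra. Given $\ell$, write $\mathfrak g^0=\mathfrak z\oplus\mathfrak l_1\oplus\dots\oplus\mathfrak l_r$, with $\mathfrak z$ the centre and the $\mathfrak l_j$ simple. The simple HC modules of $\mathfrak g\otimes S$ are exactly the modules*
$$\Pi_\ell(k_\psi\otimes N_1\otimes\dots\otimes N_r),$$
*where*

- *$N_j$ is a tensor product of simple evaluation modules for $\mathfrak l_j\otimes S$ at finitely many distinct $k$-points of $S$, one torsion-free and the others finite-dimensional;*
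- *$\psi\in(\mathfrak z\otimes S)^*$ vanishes on $\mathfrak z\otimes I$ for some ideal $I$ of finite codimension in $S$.*

*Proof.* For a finite-dimensional simple $\mathfrak a$, the ideals of $\mathfrak a\otimes S$ are the $\mathfrak a\otimes I$. So the finite-dimensional simple quotients of $L^0$ are the evaluation maps $L^0\to\mathfrak l_j$.

By Corollary 5.1 and its proof, the cuspidal $L^0$-modules are the modules $k_\psi\otimes\bigotimes N_j$ with $\psi$ arbitrary. Such a module is killed by some $\mathfrak g^0\otimes I$ of finite codimension exactly when $\psi$ satisfies the stated condition. Apply Theorem A(2). ∎

**Remark 5.3.** The character $\psi$ is overlooked in Theorem 4.3 of the arXiv version of [La]. That theorem asserts that every module parabolically induced from a simple module with bounded multiplicities is an HC module, and is a tensor product of evaluation modules. Both assertions need the correction above.

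Take $\mathfrak g=\mathfrak{sl}_2$, with standard basis $e_\pm,h$, and take $S=k[u]$ and $\mathfrak g^0=\mathfrak h$.

- If $\psi(h\otimes u^n)=n!$, then $\psi$ kills $h\otimes I$ for no nonzero ideal $I$. So $\Pi_\ell(k_\psi)$ is not an HC module.
- If $\psi(h\otimes s)=s'(0)$, then $\Pi_\ell(k_\psi)$ is an HC module. A tensor product of evaluation modules is killed by $\mathfrak g\otimes s$ for some $s$ with a simple zero at $0$, and this module is not.

**Example 5.4.** Infinite-dimensional factors $P$ appear already for the twisted current algebra
$$L=\big(h\otimes k[u^2]\big)\oplus\big(\langle e_+,e_-\rangle\otimes u\,k[u^2]\big).$$
Let $b\in k$ and $c\in k^\times$. Let $h$ act by $2x\partial_x+b$ and $e_+\otimes u$ by $x$. There are two families of modules.

- On $k[x^{\pm1}]$, let $e_-\otimes u$ act by $cx^{-1}$, and let terms of degree at least $2$ in $u$ act by zero. Here $\Lambda\ne0$.
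- On $x^\nu k[x^{\pm1}]$ with $\nu\notin\mathbb Z$, let $e_-\otimes u$ act by $c\,\partial_x$, let $h\otimes u^2$ act by $-c$, and let higher terms act by zero. Here $m=1$.

These modules are cuspidal, so they are not induced from a proper parabolic subalgebra. They are not tensor products of evaluation modules, since $L$ acts through a nonabelian solvable quotient.

In general the image of $\mathfrak n$ can have any nilpotency class. This is shown by the algebra $\langle x\partial_x,\partial_x,1,x,\dots,x^n\rangle$ acting on $x^\nu k[x^{\pm1}]$.
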